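\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\rho}{\varrho}
\newcommand{\eps}{\varepsilon}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\Nreg}{\mathcal N_{reg}}
\newcommand{\CO}{\mathcal O}
\newcommand{\CK}{\mathcal K}
\newcommand{\CE}{\mathcal E}
\newcommand{\Oph}{\operatorname{Op}_h}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\se}{\mathsf e}
\newcommand{\sa}{\mathsf a}
\newcommand{\sE}{\mathsf E}
\newcommand{\sH}{\mathsf H}

\begin{document}

\title[Frobenius functional above the Planck scale]{Mass of the Frobenius functional on balls above the Planck scale}
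\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a cuspidal representation for a lattice, co-compact or not, in a quasi-split semi-simple real group. We prove an asymptotic formula with a power saving for the mass of the Frobenius functional on balls of radius $h^\delta$ centered on the regular nilcone. For small $\delta$ the formula holds for every ball, as conjectured by A.~Reznikov. In the whole range $\delta<1/2$ it holds outside a polynomially small set of centers. The exceptional set cannot be removed: for certain co-compact lattices in $\SU(2,1)$, the conjectured upper bound fails for every $\delta>1/3$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Estimates of automorphic functions}
The size of an automorphic function at a point has been studied intensively since the work of H.~Iwaniec and P.~Sarnak \cite{IS}, in part because it controls periods and $L$-values. The Orbit Method of P.~Nelson and A.~Venkatesh \cite{NV} turns this problem into one about the distribution of a mass on a coadjoint orbit. A.~Reznikov \cite{R} showed that small balls carry little of this mass, and conjectured how much they should carry. We study his question at all polynomial scales allowed by the uncertainty principle.

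\subsubsection{Operator calculus}
Let $G$ be a connected linear semi-simple quasi-split real group with Lie algebra $\fg$. Put $n=\dim\fg$ and $2d=n-\operatorname{rank}\fg_{\mathbb C}$. We identify $\fg^*$ with $\fg$ by the Killing form, write $g\xi=\Ad(g)\xi$, and fix a Euclidean norm on $\fg$. The set $\Nreg$ of regular nilpotent elements is a finite union of orbits of dimension $2d$. The symplectic measure on an orbit is denoted by $\omega$.

Let $\pi$ be an irreducible unitary representation of $G$ and let $0<h\le1$. Following \cite{NV}, put
\[
\Oph(a)=\int_\fg\chi(hx)a^\vee(x)\pi(\exp hx)\,dx,\qquad a^\vee(x)=\int a(\zeta)e^{-i\zeta(x)}d\zeta .
\]
Here $dx$ and $d\zeta$ are dual measures, and $\chi$ is a fixed real even cutoff with small support, equal to $1$ near $0$.

Let $p_j$ be real homogeneous free generators of the invariant polynomials on $\fg^*$. Their symmetrizations act on $\pi$ by scalars $z_j$. We measure the infinitesimal character by $\Lambda(\pi)=1+\max_j|z_j|^{1/\deg p_j}$.

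\subsubsection{Automorphic representations and Frobenius functional}
Let $\Gamma\subset G$ be a lattice. Give $X=\Gamma\backslash G$ its invariant probability measure, and let $R$ denote right translation. An automorphic representation is a pair $(\pi,\nu)$, where $\nu:v\mapsto\phi_v$ is an equivariant isometry of $\pi$ into $L^2(X)$. The Frobenius functional is $I(v)=\phi_v(\bar e)$, where $\bar e=\Gamma e$.

\subsection{Kernels of automorphic operators}
A trace class operator $A=\sum s_j\langle\cdot,u_j\rangle v_j$ on $\pi$ has a kernel on $X\times X$, with diagonal $F_A=\sum s_j\phi_{v_j}\overline{\phi_{u_j}}$. We have
\[
\int_XF_A=\tr A,\qquad \|F_A\|_1\le\|A\|_1,\qquad F_{\pi(g)A\pi(g)^{-1}}=R(g)F_A .
\]
If $A=\pi(f)$ with $f\in C_c^\infty(G)$, then $F_A$ is smooth. The mass of the Frobenius functional on a symbol $a$ is
\[
E_h(a)=\langle I,\Oph(a)I\rangle=F_{\Oph(a)}(\bar e).
\]
For $\alpha\in C_c^\infty(\fg)$, $0<\delta<1/2$ and $\xi\in\Nreg$, we consider the bump of radius $h^\delta$ centered at $\xi$:
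\[
a_{h,\xi}(\zeta)=\alpha\big((\zeta-\xi)/h^\delta\big).
\]

\subsubsection{Mass distribution of Frobenius functional}
Two results are known for co-compact $\Gamma$ and a fixed tempered generic $\pi$. The first rests on Ratner's theorem and comes with no rate.

\begin{theorem}[\cite{NV}; see \cite{R}, Theorem 1.2]
For a fixed symbol $a$, we have $E_h(a)=\tr\Oph(a)+o(h^{-d})$.
\end{theorem}

\begin{theorem}[\cite{R}, Theorem 1.3]\label{R-thm}
For $\alpha\ge0$ and $0<\delta<1/2$, there is $\sigma(\delta)>0$ such that $E_h(a_{h,\xi})\ll h^{-d+\sigma(\delta)}$.
\end{theorem}

Theorem \ref{R-thm} uses the Sobolev class of $I$, found in \cite{BR} (see also \cite{BGKKS}). It does not reach the expected size, which is that of the trace, $h^{-d+2d\delta}$.

{\bf Assumptions.} We assume only that $\sup_X|\phi_v|$ is bounded by some Sobolev norm of $v$. This is automatic for co-compact $\Gamma$, and it holds for cuspidal $(\pi,\nu)$. Our main result is the following.

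\begin{theorem}\label{main}
Let $\Gamma$ be any lattice and fix $(\pi,\nu)$ as above. For every $\delta_1<1/2$ there is $\sigma\in(0,1/2)$ with the following property. For $0<\delta\le\delta_1$, $\alpha\in C_c^\infty(\fg)$ and compact $\CK\subset\Nreg$, we have, as $h\to0$,
\begin{align}
\int_\CK\big|E_h(a_{h,\xi})-\tr\Oph(a_{h,\xi})\big|\,d\omega(\xi)&\ll h^{-d+2d\delta+\sigma},\label{mean}\\
\sup_{\xi\in\CK}\big|E_h(a_{h,\xi})-\tr\Oph(a_{h,\xi})\big|&\ll h^{-d+\sigma},\label{sup}
\end{align}
and $\tr\Oph(a_{h,\xi})\ll h^{-d+2d\delta}$ for $\xi\in\CK$.

If $\Gamma$ is co-compact, $\theta>0$ and $2\delta_1+\theta<1$, then the same holds uniformly over all $(\pi,\nu)$ with $\Lambda(\pi)\le h^{-\theta}$.
\end{theorem}

The bound \eqref{sup} contains Theorem \ref{R-thm}. The bound \eqref{mean} covers the whole range of $\delta$: at $\delta=1/2$ the ball holds only a bounded number of states. It is natural to hope that \eqref{mean} holds for each individual $\xi$. This is false.

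\begin{theorem}\label{counter}
Let $G=\SU(2,1)$, so that $d=3$, and let $H=\SU(1,1)\subset G$. Let $\Gamma$ be a torsion-free co-compact lattice such that $\Gamma\cap H$ is co-compact in $H$. Infinitely many automorphic representations in the spherical unitary principal series have the following property.

Let $0<\delta<1/2$ and $\eps>0$. For every $\xi$ in a dense $G_\delta$ subset of $\Nreg$ there is $\alpha\ge0$, supported in the unit ball and with $\alpha(0)=1$, such that
\[
E_h(a_{h,\xi})\ge h^{-2+3\delta+\eps}\qquad\text{for a sequence }h\to0 .
\]
\end{theorem}

These representations are tempered and generic. For $\delta>1/3$ and small $\eps$, the lower bound exceeds the trace $h^{-3+6\delta}$ by a power of $h^{-1}$. Examples of $\Gamma$ come from the Hermitian form $|z_1|^2+|z_2|^2-\sqrt2|z_3|^2$ over $\mathbb Z[\sqrt2,i]$.

The idea of the proof of Theorem \ref{main} is as follows. If $v$ is microlocalized at $\xi$, then $|\phi_v|^2$ is almost invariant under the centralizer $\fs$ of $\xi$. This is the unipotent symmetry found in \cite{NV}. As in \cite{R}, we push $v$ towards the origin of the nilcone by a split torus. We do this in bounded steps, and restore the round shape of the microlocal support after each step, so that the process can run until the frequency is bounded.

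We then follow an entropy of the Gaussian smoothings of $|\phi_v|^2$ as a function of the covariance. It satisfies a drift-diffusion inequality in the time $t$ and the logarithm of the scale. The drift has speed arbitrarily close to $1/2$, because the torus contracts $\fg/\fs$ at the average rate $e^{-t/2}$. The Planck scale shrinks at the same rate, and this accounts for the range $\delta<1/2$.

Theorem \ref{counter} comes from the $H$-period, which has mass $h^{-2}$ concentrated along a three-dimensional cone. The use of periods to force large values goes back to Z.~Rudnick and P.~Sarnak \cite{RS}, where the representation varies.

\subsubsection{Reznikov's conjectures}
Let $\pi$ be fixed, tempered and generic, with coadjoint multiorbit $\CO_\pi$ and limit orbit $\CO\subset\Nreg$. By Appendix \ref{app},
\begin{equation}\label{trace}
\tr\Oph(a_{h,\xi})=h^{-d}\int_{h\CO_\pi}a_{h,\xi}\,d\omega+O(h^{-d+2d\delta+1-\delta}).
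\end{equation}
Suppose that $\CK\subset\CO$, $\alpha\ge0$ and $\alpha(0)>0$. Then the main term is $\asymp h^{-d+2d\delta}$, and Theorem \ref{main} gives
\[
E_h(a_{h,\xi})=\big(1+O(h^{\sigma/2})\big)\,h^{-d}\int_{h\CO_\pi}a_{h,\xi}\,d\omega
\]
in two situations:
\begin{itemize}
\item for every $\xi\in\CK$, if $\delta\le\min(\delta_1,\sigma/4d)$;
\item for $\xi\in\CK$ outside a set of measure $O(h^{\sigma/2})$, if $\delta\le\delta_1$. In particular, the formula holds for almost every $\xi$ along $h=2^{-j}$.
\end{itemize}
The first statement proves Conjectures (1) and (2) of \cite{R}, which are the sharp upper bound and the asymptotic formula for small $\delta$. It is asked in \cite{R} whether Conjecture (1) always holds for all $\delta<1/2$. Theorem \ref{counter} shows that it does not.

Conjectures (3) and (4) of \cite{R} are upper bounds for varying $\pi$. The uniform part of Theorem \ref{main} gives them when $\Lambda(\pi)\le h^{-\theta}$ with $\theta<1$. We prove nothing for $\Lambda(\pi)\asymp h^{-1}$. We also do not determine the largest $\delta$ for which there are no exceptional centers, and our $\sigma$ is small.

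\subsubsection{Remark: effective equidistribution}
It is observed in \cite{R} that an effective Ratner theorem would give Conjectures (1) and (2) for small $\delta$, and that this applies to $\operatorname{SL}_2(\mathbb R)$. Such theorems are now known for several classes of arithmetic quotients \cite{LMW,LMWY,Lin}. For a list of groups of rank at most two, P.~Sarkar \cite{Sa} deduced effective equidistribution for centralizers of regular nilpotents.

We do not use these results, and we need no arithmeticity. Section \ref{dyn-sect} does borrow ideas from that subject. They are the entropy argument of \cite{MT}, the use of submodular inequalities to preserve dimension \cite{BHZ,Lin}, and the passage from large dimension to equidistribution by a spectral gap \cite{V,LMW}.

\section{Automorphic densities, norms and operator calculus}

\subsection{Notation}
By a \emph{vector} we mean a smooth vector $v$ in $\pi\otimes\mathcal H$, where $\mathcal H$ is any separable Hilbert space with trivial action. Then $\phi_v$ takes values in $\mathcal H$, and we put $F_v(x)=\|\phi_v(x)\|^2$. No constant depends on $\mathcal H$.

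We write $\nabla$ for derivatives on $X$ along $\fg$, and put
\[
\dist(F,F')=\sup\Big\{\Big|\int_X\psi\,(F-F')\Big|:\ |\psi|\le1,\ |\nabla\psi|\le1\Big\}.
\]
The operator $R(g)$ expands this distance by a factor at most $\|\Ad g\|$, and $\dist(R(\exp Y)F,F)\le|Y|\,\|F\|_1$. To \emph{mollify at scale $r$} is to average $R(\exp ry)$ against a fixed smooth even probability density in $y$ with small support.

\subsection{Operators and norms attached to a ball}
For $\xi\in\fg$ and $h^{1/2}\le\rho\le1$, put
\[
D_Y=D_Y^{\xi,\rho}=\frac{-ih\pi(Y)-\xi(Y)}{\rho},\qquad
\|v\|_{N,\xi,\rho}^2=\sum_{l\le N}\sum_{Y_1,\dots,Y_l}\|D_{Y_1}\cdots D_{Y_l}v\|^2,
\]
where the $Y_i$ run over a basis of $\fg$. For bounded $g$ we have $\|\pi(g)v\|_{N,g\xi,\rho}\asymp\|v\|_{N,\xi,\rho}$. Define
\[
V^{\xi,\rho}(k)=\int_\fg k(y)e^{iD_y}\,dy,\qquad e^{iD_y}=e^{-i\xi(y)/\rho}\,\pi(\exp(hy/\rho)).
\]
Let $\tau(x)=(e^{\ad x}-1)/\ad x$. We call $k\in C_c^\infty(\fg)$ a \emph{bounded kernel} if it stays in a bounded subset of the Schwartz space, and $(h/\rho)\supp k$ stays in a compact set on which $\tau$ is invertible. Then $V^{\xi,\rho}(k)$ is a compact operator on $\pi$ of norm $O(1)$, and its adjoint has the same form. For $\rho=h^\delta$,
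\begin{equation}\label{OpV}
\Oph(a_{h,\xi})=V^{\xi,\rho}(k),\qquad k(y)=\chi(hy/\rho)\alpha^\vee(y).
\end{equation}
Directly from the definition,
\begin{equation}\label{equiv}
\begin{split}
\pi(g)V^{\xi,\rho}(k)\pi(g)^{-1}&=V^{g\xi,\rho}(k\circ g^{-1}),\\
V^{\xi+\rho\eta,\rho}(k)&=V^{\xi,\rho}(e^{-i\eta}k).
\end{split}
\end{equation}

\begin{lemma}\label{parts}
Let $k$ be a bounded kernel and $|Y|\le1$. Each of $D_YV^{\xi,\rho}(k)$ and $V^{\xi,\rho}(k)D_Y$ equals $V^{\xi,\rho}(k_\xi)$, where $k_\xi$ is an affine function of $\xi$ whose coefficients are bounded kernels. The same is true of $\rho[\pi(Y),V^{\xi,\rho}(k)]$.
\end{lemma}

\begin{proof}
Put $x=hy/\rho$. The formula for the differential of $\exp$ gives
\begin{equation}\label{dexp}
\begin{split}
-i\partial_Ye^{iD_y}&=\big(D_{\tau(x)Y}+\rho^{-1}\xi(\tau(x)Y-Y)\big)e^{iD_y}\\
&=e^{iD_y}\big(D_{\tau(-x)Y}+\rho^{-1}\xi(\tau(-x)Y-Y)\big).
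\end{split}
\end{equation}
Since $h\le\rho^2$, the function $\rho^{-1}(\tau(\pm x)-1)$ and all its $y$-derivatives are $O(1+|y|)$. Solve \eqref{dexp} for $D_Ye^{iD_y}$ or $e^{iD_y}D_Y$, and integrate by parts. For the last claim, differentiate \eqref{equiv} in $g$.
\end{proof}

\subsection{Wave packets}
Let $\Lambda\ge\Lambda(\pi)$, and assume that
\[
w:=(h\Lambda)^{1/2}\le1 .
\]
Fix a real even $\varphi\in C_c^\infty(\fg)$ with small support and $\int\varphi^2=1$. Put $V_\zeta=V^{\zeta,w}(\varphi)$ and $d^*\zeta=w^{-n}d\zeta$. In the rest of this section, $\xi$ lies in a fixed compact subset of $\Nreg$ and $w\le\rho\le1$. Implied constants are independent of $\pi$, $\nu$, $h$, $\Lambda$ and $\rho$.

\begin{lemma}\label{packets}
For every vector $v$,
\begin{gather}
\int\|V^{\zeta,w}(k)v\|^2d^*\zeta=\|k\|_2^2\|v\|^2,\label{pl}\\
\dist\Big(\int F_{V_\zeta v}\,d^*\zeta,\ F_v\Big)\ll w\|v\|^2,\label{meas}\\
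\int|\zeta-\xi|^{2N}\|V_\zeta v\|^2d^*\zeta\ll_N\rho^{2N}\|v\|^2_{N,\xi,\rho}.\label{mom}
\end{gather}
\end{lemma}

\begin{proof}
The first identity is Plancherel's theorem on $\fg$. Applied at each point of $X$, the same theorem gives
\[
\int F_{V_\zeta v}\,d^*\zeta=\int\varphi(y)^2R(\exp(hy/w))F_v\,dy.
\]
Since $h/w\le w$, this proves \eqref{meas}. Finally, $V_\zeta v$ is the Fourier transform of $\varphi(y)\exp(iD^{\xi,w}_y)v$ at $(\zeta-\xi)/w$. By the second line of \eqref{dexp}, the derivatives of order $N$ of this function are $\ll\|v\|_{N,\xi,w}\le(\rho/w)^N\|v\|_{N,\xi,\rho}$. This gives \eqref{mom}.
\end{proof}

\begin{lemma}\label{sing}
Let $k$ be a bounded kernel, and let $A=V^{\xi,\rho}(k)=\sum s_j\langle\cdot,u_j\rangle v_j$ be the singular value decomposition on $\pi$. Then
\[
\|u_j\|_{N,\xi,\rho}+\|v_j\|_{N,\xi,\rho}\ll_Ns_j^{-1},\qquad \|A\|_1\ll\sum s_j^{1/2}\ll h^{-d}\rho^{2d}.
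\]
\end{lemma}

\begin{proof}
The first bound follows from $s_jv_j=Au_j$, $s_ju_j=A^*v_j$ and Lemma \ref{parts}.

Let $K$ be a maximal compact subgroup, $\Omega\ge0$ its Casimir operator, and $M$ the centralizer in $K$ of a maximal split torus. Since $G$ is linear and quasi-split, $M$ is abelian and $\dim K/M=d$. By the subquotient theorem \cite{W}, $\pi|_K$ embeds in the representation induced from a character of $M$. The heat trace of $\Omega$ on that representation is at most its heat trace on $L^2(K/M)$. Hence, for $L\ge1$, the operator $\Omega$ has $O(L^d)$ eigenvalues below $L^2$ on $\pi$.

Suppose $\Omega v=\lambda v$. By Lemma \ref{parts},
\[
(1+h^2\lambda)^dV_\zeta v=V_\zeta(1+h^2\Omega)^dv=V^{\zeta,w}(k_\zeta)v,
\]
where $k_\zeta$ is a polynomial of degree at most $2d$ in $\zeta$ whose coefficients are bounded kernels. Apply \eqref{pl} to each coefficient and sum over an eigenbasis. For $r\ge1$ we get
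\begin{equation}\label{HS}
\int_{|\zeta|\le r}\|V_\zeta\|_{HS}^2\,d^*\zeta\ll r^{4d}\sum_\lambda(1+h^2\lambda)^{-2d}\ll r^{4d}h^{-d}.
\end{equation}

Let $m(s)$ be the number of $s_j\ge s$, where $s\ll1$. Take $N=16d$ and $r=C\rho s^{-1/N}$ with $C$ large. By \eqref{mom}, for $s_j\ge s$ and bounded $g$, at least half of the measure $\|V_\zeta\pi(g)v_j\|^2d^*\zeta$ lies in the ball $B(g\xi,r)$. The $\pi(g)v_j$ are orthonormal, so
\[
m(s)\le2\int_{B(g\xi,r)}\|V_\zeta\|^2_{HS}\,d^*\zeta .
\]
If $r\le1$, there are $\gg r^{-2d}$ disjoint balls of this kind, and \eqref{HS} gives $m(s)\ll h^{-d}r^{2d}$. If $r>1$, it gives $m(s)\ll h^{-d}r^{4d}$. In both cases $m(s)\ll h^{-d}\rho^{2d}s^{-1/4}$. Now sum dyadically.
\end{proof}

\subsection{The infinitesimal character}
Let $P_j$ be the symmetrization of $p_j$, evaluated on the operators $-ih\pi(Y)=\zeta(Y)+wD^{\zeta,w}_Y$. It is a real scalar, and $|P_j|\le w^2$. Symmetrization commutes with translations of the variables, so Taylor's formula gives
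\begin{equation}\label{taylor}
P_j=p_j(\zeta)+wD^{\zeta,w}_{dp_j(\zeta)}+\sum_{2\le l\le n}w^lQ_{j,l}.
\end{equation}
Here $Q_{j,l}$ is a non-commutative polynomial of degree $l$ in the $D_Y^{\zeta,w}$, with coefficients polynomial in $\zeta$. By Kostant's theorem \cite{Ko}, for regular $\xi$ the $dp_j(\xi)$ form a basis of the centralizer $\fg_\xi$, which is abelian.

The next lemma is a quantitative form of the invariance used in \cite{NV}. Its proof follows the usual argument for microlocal lifts (cf.\ \cite{SV}).

\begin{lemma}\label{inv}
For $Z\in\fg_\xi$ with $|Z|\le1$, we have $\dist(R(\exp Z)F_v,F_v)\ll w\|v\|^2_{n,\xi,w}$.
\end{lemma}

\begin{proof}
Mollify the test function $\psi$ at scale $w$. This changes it by $O(w)$, and afterwards $|\nabla^m\psi|\ll w^{1-m}$ for $m\ge1$.

View $P_j$ as a symmetric differential operator on $X$. Since $\phi_v$ is an eigenfunction, $\langle[P_j,\psi]\phi_v,\phi_v\rangle=0$. Insert \eqref{taylor} with $\zeta=\xi$, and use $[D_Y,\psi]=-i(h/w)Y\psi$. The commutator $[Q_{j,l},\psi]$ is a sum of monomials in the $D_Y$, multiplied on the left by functions of size $(h/w)^m|\nabla^m\psi|\ll h/w$, where $m\ge1$. Therefore
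\[
h\Big|\int (Z\psi)F_v\Big|\ll w^2\cdot\frac hw\,\|v\|^2_{n,\xi,w}
\]
for $Z=dp_j(\xi)$, and hence for all bounded $Z\in\fg_\xi$. Apply this to $R(\exp(-rZ))\psi$ and integrate over $0\le r\le1$.
\end{proof}

The following lemma restores the shape of a vector. Its point is that the bound \eqref{round} does not depend on how well $v$ was localized.

\begin{lemma}\label{recenter}
There are a constant $c_0>0$ and elements $g_\zeta=\exp O(|\zeta-\xi|)$, defined for $|\zeta-\xi|\le c_0$, with the following property. For a vector $v\in\pi\otimes\mathcal H$, the vector
\[
v^\flat=\big(\pi(g_\zeta)V_\zeta v\big)_{|\zeta-\xi|\le c_0}\in\pi\otimes\mathcal H\otimes L^2(d^*\zeta)
\]
satisfies
\begin{gather}
\|v^\flat\|_{N,\xi,w}\ll_N\|v\|\quad\text{for all }N,\label{round}\\
\dist(F_{v^\flat},F_v)\ll w\|v\|^2_{1,\xi,w}.\label{cost}
\end{gather}
\end{lemma}

\begin{proof}
Take an affine slice through $\xi$ transversal to the orbit. By the inverse function theorem, each $\zeta$ near $\xi$ is moved into the slice by some $g_\zeta=\exp O(|\zeta-\xi|)$ depending smoothly on $\zeta$. By Kostant's theorem, $p=(p_j)$ gives local coordinates on the slice. As $p(\xi)=0$, we get $|g_\zeta\zeta-\xi|\ll|p(\zeta)|$. Consequently
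\[
\|\pi(g_\zeta)V_\zeta v\|_{N,\xi,w}\ll(1+|p(\zeta)|/w)^N\|V_\zeta v\|_{N,\zeta,w}.
\]
By \eqref{taylor}, the scalar $p_j(\zeta)/w$ equals a polynomial in $\zeta$ and the $D_Y^{\zeta,w}$ with bounded coefficients. By Lemma \ref{parts}, each vector $(p_j(\zeta)/w)^mD^{\zeta,w}_{Y_1}\cdots D^{\zeta,w}_{Y_l}V_\zeta v$ therefore equals $V^{\zeta,w}(k_\zeta)v$, where $k_\zeta$ is a polynomial in $\zeta$ whose coefficients are bounded kernels. Applying \eqref{pl} to each coefficient proves \eqref{round}.

By \eqref{meas}, the left side of \eqref{cost} is $\ll w\|v\|^2+\int|\zeta-\xi|\,\|V_\zeta v\|^2d^*\zeta$. The integral accounts both for the translations $g_\zeta$ and for the omitted range $|\zeta-\xi|>c_0$. Now use Cauchy--Schwarz and \eqref{mom}.
\end{proof}

\section{Equidistribution of almost invariant densities}\label{dyn-sect}

Fix $\se\in\Nreg$, let $\fs=\fg_\se$, and complete $\se$ to an $\mathfrak{sl}_2$-triple. Put $\sE=\ad\se$, and let $\sH$ be the adjoint action of the neutral element. Let $\sa_t$ be the one-parameter subgroup with $\Ad\sa_t=e^{t\sH/2}$. It normalizes $\fs$, and $\sa_t\se=e^t\se$.

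\begin{theorem}\label{dyn}
For $A_0\ge1$ and $0<\kappa<1/4$ there is $\sigma>0$ with the following property. Let $F_0,\dots,F_T$ be probability densities on $X$ such that
\begin{enumerate}
\item[(H1)] $F_t\ll e^{A_0t}$;
\item[(H2)] $\dist(R(\exp Z)F_t,F_t)\ll e^{-t/2}$ for $Z\in\fs$, $|Z|\le1$;
\item[(H3)] $\dist(R(\sa_1)F_t,F_{t+1})\ll e^{-t/2}$.
\end{enumerate}
Then $\int\psi\,(F_T-1)\ll e^{-\sigma T}$ whenever $|\psi|\le1$ and $|\nabla\psi|\le e^{(1/2-\kappa)T}$.
\end{theorem}

For integral $t<T$ and $0<r<1$, put $F_{t+r}=R(\sa_r)F_t$. Then (H1) and (H2) hold for all real $t\in[0,T]$. We set
\[
c=\tfrac12-\tfrac\kappa4,\qquad \ell_0=\eta T,\qquad \CE=e^{A_0qT-\ell_0/6}.
\]
The constant $\eta\in(0,1)$ is chosen in \S\ref{iter}. Then $q>0$ is taken small in terms of $\eta$, and finally $T$ is taken large. Implied constants may depend on $\eta$ and $q$.

\subsection{Gaussian smoothing}
We first choose an inner product on $\fg$. An irreducible $\mathfrak{sl}_2$-summand of $\fg$ has a basis $x_0,\dots,x_m$ with $\sH x_j=(2j-m)x_j$, $\sE x_j=c_jx_{j+1}$ for $j<m$, and $x_m\in\fs$. Since $2c<1$, we can rescale the basis so that $c_j^2=(j+1)(m-j-2c)$ for $0\le j<m$. Declare the union of these bases orthonormal. Then $[\sE,\sE^*]$ has eigenvalue $2j-m+2c$ on $x_j$ for $j<m$, and eigenvalue $m(1-2c)$ on $x_m$. Thus $\sH$ is symmetric and
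\begin{equation}\label{comm}
[\sE,\sE^*]=\sH+2c-M_0,\qquad M_0\ge0,\quad \operatorname{Im}M_0\subset\fs .
\end{equation}

For a symmetric operator $\Sigma\ge0$ on $\fg$, let $\gamma_\Sigma$ be the centered Gaussian measure with covariance $\Sigma$. Put $P_\Sigma f(x)=\int f(x\exp y)\,d\gamma_\Sigma(y)$. Writing $g$ for $\Ad g$, we have the exact identity
\begin{equation}\label{conj}
R(g)P_\Sigma=P_{g\Sigma g^*}R(g).
\end{equation}
For small $\rho$ and $\rho^2/2\le\Sigma\le2\rho^2$, we need two approximations.

\smallskip
(G1) \emph{If $|z|\le2\rho^{9/10}$, the images of $\gamma_\Sigma$ under the maps sending $y$ to $\exp(y+z)$, $\exp z\exp y$ and $\exp y\exp z$ differ by $O(\rho^{1/2})$ in total variation.}

Indeed, the range $|y|>\rho^{9/10}$ has negligible mass. On the rest, the logarithm of either product is $y+z+b(y)$, with $b=O(\rho^{9/5})$ and $\nabla b=O(\rho^{9/10})$. This perturbation multiplies the Gaussian density by $1+O(\rho^{7/10})$.

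\smallskip
(G2) \emph{For probability densities $F$ and $F'$, we have $\|P_\Sigma(F-F')\|_1\ll\rho+\rho^{-1}\dist(F,F')$.}

Indeed, cut off $\gamma_\Sigma$ smoothly to a fixed small neighborhood of $0$ and renormalize. This changes it by $O(\rho)$ in total variation. The resulting operator $\widetilde P_\Sigma$ is convolution with a smooth density on $G$ whose derivatives of order $j$ have $L^1$-norm $O(\rho^{-j})$. Now (G2) follows by duality.

\subsection{A differential inequality}
For a probability density $f$, put
\[
\Psi(f)=\int_Xf^{1+q}-1=\int_X\big(f^{1+q}-1-(1+q)(f-1)\big).
\]
The second expression shows that
\begin{equation}\label{orlicz}
\Psi(f)\asymp\int_X\min\big(|f-1|^2,|f-1|^{1+q}\big).
\end{equation}
For probability densities $f,f'\ll e^{A_0T}$ we have
\begin{equation}\label{cont}
|\Psi(f)-\Psi(f')|\ll e^{A_0qT}\|f-f'\|_1 .
\end{equation}
We shall use the tensorization inequality of R.~Lata\l a and K.~Oleszkiewicz \cite{LO}. Let $f\ge0$ be a bounded function on a product of two probability spaces, with partial expectations $\mathbb E_1$, $\mathbb E_2$ and $\mathbb E=\mathbb E_1\mathbb E_2$. Then for $0\le q\le1$,
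\begin{equation}\label{LO}
\mathbb E\big[(\mathbb E_1f)^{1+q}\big]+\mathbb E\big[(\mathbb E_2f)^{1+q}\big]\le\mathbb E\big[f^{1+q}\big]+(\mathbb Ef)^{1+q}.
\end{equation}

The quantity
\[
U(t,\ell)=\Psi(P_{e^{-2\ell}}F_t)\ge0
\]
measures how far $F_t$ is from uniform at scale $e^{-\ell}$. By (H1), $U(t,\ell)\ll e^{A_0qt}$.

\begin{proposition}\label{pde}
On the region $\ell_0\le\ell\le t/2-\ell_0$ there is a function $J=O(e^{A_0qT})$, of class $C^1$ in $\ell$, such that for non-integral $t$,
\begin{gather}
\partial_tU+c\,\partial_\ell U\le\partial_\ell J+O(\CE),\label{drift}\\
-O(\CE)\le J\le C_1\partial_\ell U+O(\CE).\label{flux}
\end{gather}
Here $C_1$ depends only on $G$ and $c$. Moreover, $\partial_\ell U\ge-O(\CE)$ for all $t$, and at integral $t$ the function $U$ jumps by $O(\CE)$.
\end{proposition}

\begin{proof}
Fix $(t,\ell)$ and put $\rho=e^{-\ell}$. For symmetric $M$ near $1$, put $f_M=P_{\rho^2M}F_t$ and $u(M)=\Psi(f_M)$. Write $u'$ and $u''$ for the derivatives of $u$ at $M=1$.

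\emph{Smoothness.} Let $\mu_j(x)=\int F_t(x\exp y)(1+|y|/\rho)^{2j}d\gamma_{\rho^2M}(y)$. For $j\le3$, the $M$-derivatives of $f_M$ of order $j$ are $\ll\mu_j\le\mu_0^{1-j/3}\mu_3^{j/3}$. Hence the derivatives of $f_M^{1+q}$ of order at most three are $\ll\mu_0^q\mu_3$. Since $\int_X\mu_3\ll1$, the $C^3$-norm of $u$ is $O(e^{A_0qT})$.

Put $r=e^{-\ell_0/6}$. In our region both $\rho^{1/2}$ and $\rho^{-1}e^{-t/2}$ are at most $r^3$. By \eqref{cont}, each use of (G1), or of (G2) together with (H2) or (H3), changes $\Psi$ by $O(r^2\CE)$. This gives the claim about jumps. The remainder in the second order Taylor expansion of $u$ at distance $O(r)$ is also $O(r^2\CE)$.

\emph{Two inequalities.} Let $M_1,M_2\ge0$ be bounded. For $x\in X$, consider
\[
f(z_1,z_2)=\int F_t(x\exp(y+z_1+z_2))\,d\gamma_{\rho^2}(y),
\]
where $z_i$ is distributed according to $\gamma_{r\rho^2M_i}$. Apply \eqref{LO} to $f$ and integrate over $x$. Discard the negligible range where some $|z_i|>\rho^{9/10}$. By (G1), the functions $f$, $\mathbb E_if$ and $\mathbb Ef$ of $x$ are then within $O(r^3)$ in $L^1(X)$ of right translates of $f_1$, $f_{1+rM_i}$ and $f_{1+rM_1+rM_2}$ respectively. As $\Psi$ is translation invariant,
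\[
u(1+rM_1)+u(1+rM_2)\le u(1)+u(1+rM_1+rM_2)+O(r^2\CE).
\]
Jensen's inequality gives $u(1+rM_1)\le u(1)+O(r^2\CE)$ in the same way. Hence
\begin{equation}\label{signs}
u'(M_1)\le O(\CE),\qquad u''(M_1,M_2)\ge-O(\CE).
\end{equation}

\emph{Two identities.} The measure $\gamma_{r\rho^2M_0}$ is carried by $\fs$. So (G1), (G2) and (H2) give $u(1+rM_0)=u(1)+O(r^2\CE)$. Thus $u'(M_0)=O(\CE)$.

Since $\se\in\fs$, \eqref{conj}, (G2) and (H2) give $u(e^{r\sE}e^{r\sE^*})=u(1)+O(r^2\CE)$. With $W=\sE+\sE^*$,
\[
e^{r\sE}e^{r\sE^*}=1+rW+\tfrac{r^2}2\big(W^2+[\sE,\sE^*]\big)+O(r^3).
\]
Add the relations for $r$ and $-r$, and use \eqref{comm}. We get
\begin{equation}\label{key}
-u'(\sH)-2c\,u'(1)=u''(W,W)+u'(W^2)+O(\CE).
\end{equation}

\emph{Conclusion.} By \eqref{conj}, $U(t+s,\ell)=u(e^{-s\sH})$ for small $s$. Hence $\partial_tU=-u'(\sH)$. Also $\partial_\ell U=-2u'(1)$. So the left side of \eqref{key} is $\partial_tU+c\,\partial_\ell U$.

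Let $W=\sum\lambda_i\Pi_i$ be the spectral decomposition. By \eqref{signs},
\[
u''(W^2,1)-u''(W,W)=\tfrac12\sum_{i,j}(\lambda_i-\lambda_j)^2u''(\Pi_i,\Pi_j)\ge-O(\CE).
\]
Put $J=-\frac12u'(W^2)$. Then $\partial_\ell J=u''(W^2,1)+u'(W^2)$, and \eqref{drift} follows. The first inequality of \eqref{signs}, applied to $W^2$, $\|W\|^2-W^2$ and $1$, gives \eqref{flux} with $C_1=\|W\|^2/4$, and the lower bound for $\partial_\ell U$.
\end{proof}

\subsection{From the scale $e^{-\ell_0}$ to finer scales}

\begin{proposition}\label{transport}
If $t_*\le T$ and $\ell_0\le\ell_*\le ct_*-2\ell_0$, then
\[
U(t_*,\ell_*)\le e^{q\ell_0}\sup_{t_*-\ell_*/c\le t\le t_*}U(t,\ell_0)+e^{-qT}.
\]
\end{proposition}

\begin{proof}
Put $\beta=q^{2/3}$ and $\vartheta(y)=(1+e^{\beta y})^{-1}$. Then $0\le-\vartheta'\le\beta\vartheta$ and $|\vartheta''|\le\beta^2\vartheta$. We evaluate $\vartheta$ at $y=\ell-\ell_*+c(t_*-t)$. For $2\ell_0/c\le t\le t_*$, put
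\[
Q(t)=\int_{\ell_0}^{ct-\ell_0}\vartheta\,U(t,\ell)\,d\ell .
\]
Then $Q(2\ell_0/c)=0$, and $Q$ jumps by $O(T\CE)$ at integers. Both the weight and the upper endpoint move with speed $c$. So \eqref{drift} gives
\[
Q'\le c\,\vartheta U\big|_{\ell=\ell_0}+\int\vartheta\,\partial_\ell J\,d\ell+O(T\CE).
\]
Integrate by parts, apply \eqref{flux}, and integrate by parts again:
\[
\int\vartheta\,\partial_\ell J\,d\ell\le\Big[\vartheta J+C_1|\vartheta'|U\Big]_{\ell_0}^{ct-\ell_0}+C_1\int\vartheta''U\,d\ell+O(T\CE).
\]
The lower endpoint contributes at most $O(\CE)$. At the upper endpoint $y\ge\ell_0$, so its contribution is $O(e^{A_0qT-\beta\ell_0})$. Hence
\[
Q'\le C_1\beta^2Q+c\,\vartheta U\big|_{\ell=\ell_0}+O\big(e^{A_0qT-\beta\ell_0}+T\CE\big).
\]
If $t\le t_*-\ell_*/c$, then $y\ge\ell_0$ at the lower endpoint too, and the middle term is absorbed in the error.

Keeping only $\ell_*\le\ell\le\ell_*+1$ in the integral gives $Q(t_*)\ge\frac14U(t_*,\ell_*)-O(\CE)$. By Gr\"onwall's inequality,
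\[
U(t_*,\ell_*)\ll Te^{C_1\beta^2T}\Big(\sup_{t_*-\ell_*/c\le t\le t_*}U(t,\ell_0)+e^{A_0qT-\beta\ell_0}+T\CE\Big).
\]
For $q$ small enough, $C_1\beta^2\le q\eta/2$ and $(A_0+3)q\le\eta\min(\beta,1/6)$. The claim follows for large $T$.
\end{proof}

\subsection{The spectral gap}
We use polynomial decay of matrix coefficients. There are $c_1\in(0,1)$ and an $L^2$-Sobolev norm $\mathcal S_k$ such that
\begin{equation}\label{mix}
|\langle R(\exp r\se)f,f\rangle|\ll(1+|r|)^{-c_1}\mathcal S_k(f)^2\qquad\text{if }\textstyle\int_Xf=0.
\end{equation}
See \cite[\S3]{KM} and \cite{KS} for irreducible lattices; note that $G$ has no compact factors. The general case follows by passing to a finite cover of $X$ which is a product of irreducible quotients, since $\se$ has a non-zero component in each simple factor.

\begin{proposition}\label{gap}
There is $L_1\ge2$, depending only on $X$, such that for $t\ge2L_1\ell_0$,
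\[
U(t,\ell_0)\ll e^{-4q\ell_0}U(t,L_1\ell_0)+\CE .
\]
\end{proposition}

\begin{proof}
Let $\mathcal A$ be the average of $R(\exp r\se)$ over $0\le r\le e^{L_0\ell_0}$, and put $\mathcal Q=\widetilde P_{e^{-2\ell_0}}\mathcal A$. For $f$ of mean zero, \eqref{mix} gives $\|\mathcal Q^*f\|_2^2\ll e^{(2k-c_1L_0)\ell_0}\|f\|_2^2$. Take $L_0=(2k+5)/c_1$. Then the operator $\mathcal Q_0f=\mathcal Qf-\int f$ has norm at most $e^{-2\ell_0}$ on $L^2$, and at most $2$ on $L^1$. By interpolation,
\[
\|\mathcal Q_0f\|_{1+q}^{1+q}\ll e^{-4q\ell_0}\|f\|_{1+q}^{1+q}.
\]
For a probability density $f$, write $f-1=f'+f''$, where $f'$ is supported on $\{f\le2\}$ and $f''$ on $\{f>2\}$. By \eqref{orlicz},
\[
\Psi(\mathcal Qf)\ll\|\mathcal Q_0f'\|_2^2+\|\mathcal Q_0f''\|_{1+q}^{1+q}\ll e^{-4q\ell_0}\Psi(f).
\]

Take $L_1=(n+1)L_0+2$ and $f=P_{e^{-2L_1\ell_0}}F_t$. Since $\|e^{r\sE}\|\ll(1+|r|)^n$, repeated use of (H2) gives
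\[
\dist(\mathcal Af,F_t)\ll e^{(n+1)L_0\ell_0}\big(e^{-L_1\ell_0}+e^{-t/2}\big)\ll e^{-2\ell_0}.
\]
By (G2) and \eqref{cont}, $\Psi(\mathcal Qf)=U(t,\ell_0)+O(\CE)$.
\end{proof}

\subsection{Proof of Theorem \ref{dyn}}\label{iter}
Put $L=(L_1+2)/c$ and $\eta=\kappa/(L(A_0L+3))$. Let $m(t)=\sup_{t\le t'\le T}U(t',\ell_0)$. Combine Proposition \ref{gap} with Proposition \ref{transport} for $\ell_*=L_1\ell_0$. For large $T$ we get
\[
m(t)\le e^{-2q\ell_0}m(t-L\ell_0)+e^{-qT}\qquad(L\ell_0\le t\le T).
\]
In particular $m(L\ell_0)\le\frac12m(0)+1$. For $t\le L\ell_0$, (H1) gives $U(t,\ell_0)\ll e^{A_0Lq\ell_0}$. These two bounds imply $m(0)\ll e^{A_0Lq\ell_0}$. Iterating,
\[
m(t)\ll e^{(A_0L+2)q\ell_0-2qt/L}+e^{-qT}.
\]

Apply Proposition \ref{transport} once more, with $t_*=T$ and $\ell_*=(c-\kappa/2)T$. This is allowed because $\eta\le\kappa/4$. Since $T-\ell_*/c\ge\kappa T$,
\[
U(T,\ell_*)\le e^{q\ell_0}m(\kappa T)+e^{-qT}\ll e^{-q\kappa T/L}.
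\]
By \eqref{orlicz}, $\|P_{e^{-2\ell_*}}F_T-1\|_1\ll e^{-q\kappa T/2L}$. Removing the smoothing changes the integral against $\psi$ by $O(e^{-\ell_*}\sup|\nabla\psi|)=O(e^{-\kappa T/4})$. \qed

\section{Proof of Theorem \ref{main}}

For fixed $\pi$ we take $\Lambda=\Lambda(\pi)$. For the uniform statement we take $\Lambda=h^{-\theta}$. Put $w=(h\Lambda)^{1/2}$ and $\rho=h^\delta$. There is $\kappa\in(0,1/4)$, depending only on $\delta_1$ and $\theta$, such that $\rho\ge w^{1-2\kappa}$ for small $h$. Call $\psi$ \emph{admissible} if
\[
\int_X\psi=0,\qquad|\psi|\ll1,\qquad|\nabla\psi|\ll w^{-1+\kappa}.
\]
The point $\xi$ stays in a compact subset of $\Nreg$.

\subsection{}
We claim that for some $\sigma_1\in(0,\kappa]$, independent of $\delta$, every vector $v$ and every admissible $\psi$ satisfy
\begin{equation}\label{que}
\int\psi F_v\ll w^{\sigma_1}\|v\|^2_{1,\xi,w}.
\end{equation}
Translating by a bounded element, we may assume that $\xi$ is one of finitely many points $\se$. Enlarging $\Lambda$ by a bounded factor, we may assume that $w=e^{-T/2}$ with $T$ an integer. We may also assume that $\|v\|=1$ and that $w\|v\|^2_{1,\se,w}$ is small, since otherwise \eqref{que} is trivial.

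By \eqref{cost}, tested on the constant function, $\|v^\flat\|\ge1/2$. Put $v_T=v^\flat/\|v^\flat\|$. Then
\[
\int\psi F_v=\int\psi F_{v_T}+O\big(w^\kappa\|v\|^2_{1,\se,w}\big).
\]
For an integer $0\le t\le T$, let $\|\cdot\|_{N;t}$ be the norm $\|\cdot\|_{N,\se,w}$ formed with $h_t=e^{-t}/\Lambda$ and $w_t=e^{-t/2}$ in place of $h$ and $w$. By \eqref{round}, there are constants $C_N$ such that $\|u^\flat\|_{N;t}\le\frac12C_N\|u\|$ for all $u$ and $t$, where $u^\flat$ is formed with the same parameters. In particular $\|v_T\|_{N;T}\le C_N$.

Suppose $v_t$ is a unit vector with $\|v_t\|_{N;t}\le C_N$ for all $N$. Since $\sa_{-1}\se/h_t=\se/h_{t-1}$, the vector $u=\pi(\sa_{-1})v_t$ has $\|u\|_{1;t-1}\ll C_1$. Apply Lemma \ref{recenter} with the parameters $h_{t-1}$ and $w_{t-1}$. It gives $\dist(F_{u^\flat},F_u)\ll e^{-t/2}$. If $t$ exceeds a fixed constant, then $\|u^\flat\|\ge1/2$, and $v_{t-1}=u^\flat/\|u^\flat\|$ satisfies $\|v_{t-1}\|_{N;t-1}\le C_N$ with the \emph{same} constants. For the remaining bounded number of steps, put $v_{t-1}=u$.

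The densities $F_t=F_{v_t}$ satisfy (H3) by construction, and (H2) by Lemma \ref{inv}. For fixed $(\pi,\nu)$ they satisfy (H1), because the Sobolev norm of order $k$ of $v_t$ is $O(h_t^{-k})$. In the uniform case $X$ is compact, and we mollify $F_t$ at scale $e^{-t/2}$. This moves $F_t$ by $O(e^{-t/2})$ in the distance $\dist$. So it preserves (H2) and (H3), and it changes $\int\psi F_T$ by $O(w^\kappa)$. It also gives (H1) with $A_0=n/2$, independently of $(\pi,\nu)$. Theorem \ref{dyn}, applied with $\kappa/2$, now proves \eqref{que}.

\subsection{}
Next we treat vectors localized at the larger scale $\rho$. By \eqref{meas} and \eqref{mom},
\[
\int\psi F_v=\int_{|\zeta-\xi|\le c_0}\int_X\big(R(g_\zeta)\psi\big)F_{\pi(g_\zeta)V_\zeta v}\,d^*\zeta+O\big(w^\kappa\|v\|^2+\rho^{2N}\|v\|^2_{N,\xi,\rho}\big).
\]
Each $R(g_\zeta)\psi$ is admissible. Applying \eqref{que} and then \eqref{round}, we get
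\begin{equation}\label{wide}
\int\psi F_v\ll_Nw^{\sigma_1}\|v\|^2+\rho^{2N}\|v\|^2_{N,\xi,\rho}.
\end{equation}

Let $A=V^{\xi,\rho}(k)$ with a bounded kernel $k$. We claim that
\begin{equation}\label{L1}
\|F_A-\tr A\|_1\ll w^{\sigma_1}h^{-d}\rho^{2d}.
\end{equation}
It suffices to bound $\int\psi F_A$ for $\psi$ of mean zero with $|\psi|\le1$. Mollify $\psi$ at scale $w^{1-\kappa}$, which makes it admissible. By Lemmas \ref{parts} and \ref{sing}, the integral changes by
\[
\ll w^{1-\kappa}\sup_{|Y|\le1}\|[\pi(Y),A]\|_1\ll w^{1-\kappa}\rho^{-1}h^{-d}\rho^{2d}\le w^\kappa h^{-d}\rho^{2d}.
\]
Now take the singular value decomposition of $A$. By polarization of \eqref{wide} and Lemma \ref{sing},
\[
\int\psi\,\phi_{v_j}\overline{\phi_{u_j}}\ll\min\big(1,\ w^{\sigma_1}+\rho^{2N}s_j^{-2}\big)\le w^{\sigma_1}+\rho^{N/2}s_j^{-1/2}.
\]
Choose $N\ge1/\delta$, so that $\rho^{N/2}\le w$. Multiply by $s_j$ and sum, using Lemma \ref{sing}. This proves \eqref{L1}.

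\subsection{}
It remains to pass from an average over $X$ to the point $\bar e$. Fix $\xi_0\in\Nreg$ and a compact neighborhood $B$ of the identity in $G$. It is enough to treat $\xi$ in a small neighborhood of $\xi_0$ in $\Nreg$. With $k$ as in \eqref{OpV}, put
\[
A_{g,\eta}=V^{\xi_0,\rho}\big(e^{-i\eta}\cdot(k\circ g)\big),\qquad \Delta(x)=\sup_{g\in B,\ |\eta|\le1}\big|F_{A_{g,\eta}}(x)-\tr A_{g,\eta}\big|.
\]
All derivatives of $e^{-i\eta}\cdot(k\circ g)$ in $(g,\eta)\in G\times\fg$ are bounded kernels. So the Sobolev inequality in $(g,\eta)$ and \eqref{L1} give $\|\Delta\|_1\ll w^{\sigma_1}h^{-d}\rho^{2d}$.

Let $B_\xi=\{g\in B:|g^{-1}\xi-\xi_0|\le\rho\}$. The orbit map is a submersion onto a manifold of dimension $2d$, so $B_\xi$ has measure $\gg\rho^{2d}$. For $g\in B_\xi$, write $g^{-1}\xi=\xi_0+\rho\eta$. By \eqref{equiv}, $\Oph(a_{h,\xi})=\pi(g)A_{g,\eta}\pi(g)^{-1}$. Hence
\[
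\big|E_h(a_{h,\xi})-\tr\Oph(a_{h,\xi})\big|\ll\rho^{-2d}\int_{B_\xi}\Delta(\bar eg)\,dg .
\]
We have $\int_B\Delta(\bar eg)\,dg\ll\|\Delta\|_1$, and $w^{\sigma_1}\ll h^\sigma$ for some $\sigma>0$ independent of $\delta$. This proves \eqref{sup}. For given $g$, the set of $\xi$ with $g\in B_\xi$ has $\omega$-measure $O(\rho^{2d})$, so integration in $\xi$ proves \eqref{mean}. The bound on the trace is part of Lemma \ref{sing}. \qed

\section{Proof of Theorem \ref{counter}}

\subsection{}
Choose a maximal compact subgroup $K$ and a minimal parabolic subgroup $MAN$ with $A\subset H$ and $M=Z_K(A)$. Let $\fg_{\pm1}$ and $\fg_{\pm2}$ be the restricted root spaces. The Lie algebra of $H$ is $\fg_{-2}+\mathfrak a+\fg_2$, and $M$ centralizes $H$. The non-zero elements of $\fg_1$ are regular nilpotent, and $\Nreg$ is a single orbit.

Push the invariant probability measure on $\bar eH$ to the compact manifold $X/K$. The result is singular, so it is not a finite sum of Laplace eigenfunctions. Thus there are eigenfunctions with arbitrarily large eigenvalue and non-zero $H$-period. Such an eigenfunction generates a spherical unitary principal series $(\pi,\nu)$. Fix one, and put
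\[
\mathcal P(v)=\int_M\int_{\bar eH}\phi_v(xm)\,dx\,dm .
\]
This functional is $HM$-invariant and is non-zero on the spherical vector. For some compact $\mathcal F\subset G$,
\begin{equation}\label{period}
|\mathcal P(v)|\le\sup_{g\in\mathcal F}|I(\pi(g)v)| .
\end{equation}

Realize $\pi$ on $L^2(\bar N)$, with coordinates $(z,t)\in\fg_{-1}\times\fg_{-2}=\mathbb C\times\mathbb R$. The group $\exp\fg_{-2}$ translates $t$, and $M$ rotates $z$. The group $A$ acts by $f\mapsto r^{2+s}f(rz,r^2t)$, for a fixed $s\in i\mathbb R$. The restriction of $\mathcal P$ to $C_c^\infty(\bar N)$ is non-zero. Otherwise $\mathcal P$ would be supported at one point of $G/MAN$, and $H$ fixes no point there.

By invariance, $\mathcal P(f)=\lambda(\int f\,dt)$, where $\lambda\ne0$ is a radial distribution on $\mathbb C$, homogeneous of degree $-2+s$. Its Fourier transform is radial and homogeneous of degree $-s$. No non-zero distribution supported at $0$ has that degree. Hence $\hat\lambda(\eta)$ is a non-zero multiple of $|\eta|^{-s}$.

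\subsection{}
We may assume $\delta+\eps/4<1/2$. Put $\rho=h^\delta$ and $\rho_1=h^{\delta+\eps/4}$. Fix smooth compactly supported functions $f_1$ and $f_2$ with $f_1(0)=1$ and $\int f_2=1$. Put
\[
f(z,t)=f_1(\rho_1z/h)\,f_2(t/\rho_1)\,e^{i\operatorname{Re}z/h}.
\]
Then $\|f\|^2\asymp h^2/\rho_1$. By dominated convergence, as $h\to0$,
\[
|\mathcal P(f)|\asymp\rho_1\Big|\int\hat f_1(\eta)\,|1+\rho_1\eta|^{-s}d\eta\Big|\asymp\rho_1 .
\]

The operator $\pi(Y)$ is a smooth vector field $Y^\sharp$ plus a smooth function. Define $\xi_1(Y)=(Y^\sharp\operatorname{Re}z)(0)$. This functional vanishes on $\fg_{-2}$ and on the Lie algebra of $MAN$, so $\xi_1$ is a non-zero element of $\fg_1$.

The amplitude of $f$ is supported within $O(\rho_1)$ of $0$, and its derivatives of order $j$ are $O((\rho_1/h)^j)$. The operator $D_Y^{\xi_1,\rho_1}$ acts on amplitudes by
\[
\rho_1^{-1}\big(Y^\sharp\operatorname{Re}z-\xi_1(Y)\big)-i(h/\rho_1)\pi(Y).
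\]
It preserves the support and these bounds. So $\|f\|_{N,\xi_1,\rho_1}\ll_N\|f\|$ for all $N$.

Every $\Gamma$-orbit in $\Nreg$ is dense. This follows from Ratner's theorem as in \cite{NV}, and also from Theorem \ref{dyn}. Indeed, let $\mu$ be an $\exp\fs$-invariant probability measure on $X$. The measures $R(\sa_{t-T})\mu$, mollified at scale $e^{-t/2}$, satisfy (H1)--(H3). Letting $T\to\infty$ shows that $\mu$ is the invariant measure. Since $\exp\fs$ is abelian, each of its orbit closures carries an invariant probability measure, and so equals $X$. Thus $\Gamma g\exp\fs$ is dense in $G$ for every $g$.

Let $\mathcal U\subset\Nreg$ be open, bounded and non-empty. Finitely many $\Gamma$-translates of $\mathcal U$ cover $\mathcal F\xi_1$, and $I$ is $\Gamma$-invariant. By \eqref{period}, for every small $h$ there are therefore a point $\xi\in\mathcal U$ and a unit vector $v\in\pi$, a bounded translate of $f/\|f\|$, such that
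\begin{equation}\label{large}
|I(v)|^2\gg h^{-2}\rho_1^3,\qquad\|v\|_{N,\xi,\rho_1}\ll_N1 .
\end{equation}
The implied constants depend on $\mathcal U$.

\subsection{}
Since $\Oph$ is only approximately positive, one more step is needed. We use two consequences of the composition formula in \cite[\S\S4--5 and Theorem 7.4]{NV}. Let $a$ and $a'$ be the symbols $a_{h,\xi}$ attached to fixed $\alpha$ and $\alpha'$.
\begin{enumerate}
\item $\|\Oph(a)\Oph(a')-\Oph(aa')\|\ll h^{1-2\delta}$.
\item If $\alpha'=1$ near $\supp\alpha$, then both $\Oph(a)\Oph(a')$ and $\Oph(a')\Oph(a)$ equal $\Oph(a)$ up to a negligible operator. This means one of norm $O(h^\infty)$ between any two Sobolev spaces of $\pi$.
\end{enumerate}

Fix a smooth $b\ge0$, supported in the open unit ball and equal to $1$ for $|\zeta|\le2/3$. For $0\le j\le j_0$, put $b_j(\zeta)=b(2^{j_0-j}\zeta)$. Let $B_j$ be the self-adjoint operator $\Oph(a_{h,\xi})$ for $\alpha=b_j$. Let $\mathcal M_j(h,\xi)$ be the mass $E_h(a_{h,\xi})$ for $\alpha=b_j^2$. Put $m_j=\|I\circ B_j\|^2=F_{B_j^2}(\bar e)$. By Lemma \ref{parts}, $m_j\ll h^{-C}$, where $C$ depends only on the Sobolev order of $I$. We fix $j_0>C/(1/2-\delta)$.

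The kernel \eqref{OpV} of $B_0$ has integral $1+O(h^\infty)$, and its higher moments are $O(h^\infty)$. Expand $\exp(iD^{\xi,\rho}_y)v$ by Taylor's formula in $y$. By \eqref{large}, the remainder of order $N$ is $O((|y|\rho_1/\rho)^N)$. Hence $\|B_0v-v\|=O(h^\infty)$. All Sobolev norms of $B_0v-v$ are polynomially bounded in $h^{-1}$, so by interpolation they are all $O(h^\infty)$. Thus \eqref{large} gives $m_0\gg h^{-2}\rho_1^3\ge1$.

By the choice of $j_0$, for small $h$ there is a least $j<j_0$ with $m_{j+1}\le h^{\delta-1/2}m_j$. For this $j$ we have $m_j\ge m_0$. Let $B'$ be the operator attached to $b_j^2$, minus $B_j^2$. By (1) and (2), $\|B'\|\ll h^{1-2\delta}$, and $B'-B_{j+1}B'B_{j+1}$ is negligible. Therefore, for small $h$,
\[
\mathcal M_j(h,\xi)=m_j+O(h^{1-2\delta}m_{j+1})+O(h^\infty)\ge\tfrac12m_0>h^{-2+3\delta+\eps}.
\]

We have shown that the open set
\[
\mathcal U_h=\Big\{\xi\in\Nreg:\ \max_{j<j_0}\mathcal M_j(h,\xi)>h^{-2+3\delta+\eps}\Big\}
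\]
meets any given non-empty open set once $h$ is small. By Baire's theorem, $\bigcap_{m\ge1}\bigcup_{h<1/m}\mathcal U_h$ is a dense $G_\delta$. For $\xi$ in this set, a single index $j$ serves for a sequence $h\to0$. Take $\alpha=b_j^2$. \qed

\appendix
\section{The main term}\label{app}

We verify \eqref{trace}. Let $j$ be the Jacobian of $\exp$. For tempered $\pi$, the Kirillov--Rossmann formula (\cite{Ro}; \cite[\S6]{NV}) states that the character of $\pi$ at $\exp x$, for $x$ near $0$, is $j(x)^{-1/2}\int_{\CO_\pi}e^{i\zeta(x)}d\omega(\zeta)$. With $\rho=h^\delta$, it gives
\[
\tr\Oph(a_{h,\xi})=h^{-d}\int_{h\CO_\pi}\tilde\alpha\Big(\frac{\zeta-\xi}\rho\Big)d\omega(\zeta),
\]
where $\tilde\alpha^\vee(y)=(\chi j^{-1/2})(hy/\rho)\,\alpha^\vee(y)$. Every Schwartz seminorm of $\tilde\alpha-\alpha$ is $O(h/\rho)$.

For $r\ge1$, the ball $B(\xi,r)$ has measure $O(r^d)$ in $h\CO_\pi$, uniformly in $h$ \cite[\S11.3]{NV}. Packing translates as in Lemma \ref{sing} gives the bound $O(r^{2d})$ for $r\le1$. A dyadic sum now proves \eqref{trace}.

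If $\xi\in\CO$, then near $\xi$ the set $h\CO_\pi$ is a level set of the submersion $(p_j)$, at a level $O(h^2)$. So the integral in \eqref{trace} is $\asymp\rho^{2d}$ when $\alpha\ge0$ and $\alpha(0)>0$.

\end{document}
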